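\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=magenta]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Aut}{\operatorname{Aut}}
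\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\rC}{\operatorname{C}}
\newcommand{\rL}{\operatorname{L}}
\newcommand{\rM}{\operatorname{M}}

\begin{document}

\title[Noncommutative superrigidity of higher rank lattices]{Noncommutative superrigidity from higher rank lattices to mapping class groups and $\Out(\F_n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove von Neumann algebraic versions of the Farb--Kaimanovich--Masur and Bridson--Wade superrigidity theorems. Let $\Gamma$ be a lattice in a higher rank simple Lie group with trivial center, and let $\Lambda$ be a mapping class group or $\Out(\F_n)$. Then every homomorphism from $\Gamma$ to the unitary group of a tracial crossed product $N \rtimes \Lambda$ can be intertwined into $N$. In particular, $\rL(\Gamma)$ embeds into no amplification of $\rL(\Lambda)$. We also show that the literal analogue of Margulis' superrigidity fails for linear targets: there is an embedding $\rL(\SL_3(\Z)) \to \rL(\SL_7(\Z))$ no part of which comes from a virtual group homomorphism.
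\end{abstract}

\keywords{Connes' rigidity conjecture; Higher rank lattices; Mapping class groups; Superrigidity; von Neumann algebras}

\maketitle

\section{Introduction and statement of the main results}

Let $G$ be a connected semisimple real Lie group with trivial center, $\Gamma < G$ a lattice and $\Lambda$ a countable group. In higher rank, Connes' rigidity conjecture asks that $\rL(\Gamma)$ determine $G$. Houdayer \cite{Ho24} showed that the rank of $G$ is recovered as soon as a certain ucp (unital completely positive) map between noncommutative Poisson boundaries is normal. For lattices with property (T), the conjecture is proved in the recent preprint \cite{OAI26}, which describes all finite index $\rL(\Gamma)$-$\rL(\Lambda)$-bimodules for icc groups $\Lambda$.

That result is the counterpart of Mostow's rigidity theorem. The counterpart of {\em superrigidity} is the problem of describing all homomorphisms $\pi : \Gamma \to \mathscr U(\rL(\Lambda))$, with no condition on the index. Character rigidity \cite{Be07, Pe14, BH21} identifies the abstract algebra $\pi(\Gamma)''$, but it does not tell which algebras $\rL(\Lambda)$ contain a copy of $\rL(\Gamma)$. For group homomorphisms $\Gamma \to \Lambda$, there are three classical families of targets: linear groups \cite{Ma91}, mapping class groups \cite{KM96, FM98} and the groups $\Out(\F_n)$ \cite{BW11}. In the last two cases the image is always finite. Haettel \cite{Ha20} gave a common proof, and Guirardel--Horbez--L\'ecureux \cite{GHL22} extended the statement to measurable cocycles. We solve the von Neumann algebraic problem for these two families.

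Denote by $\sS$ the smallest class of countable groups that is stable under subgroups, extensions and finite index overgroups, and that contains
\begin{itemize}
\item the amenable groups and the hyperbolic groups,
\item the mapping class groups of connected orientable surfaces of finite type,
\item the groups $\Out(A)$, where $A$ is torsion-free hyperbolic.
\end{itemize}
Thus $\sS$ contains $\Out(\F_n)$, $\Aut(\F_n)$ and the braid groups. All von Neumann algebras are assumed to have separable predual, and $\prec$ denotes Popa's intertwining relation \cite{Po06}. Our main theorem allows arbitrary tracial coefficients.

\begin{letterthm}\label{thm-main}
Assume that every simple factor of $G$ has real rank at least $2$. Let $\Lambda \in \sS$, let $\Lambda \curvearrowright (N, \tau)$ be any trace preserving action on a tracial von Neumann algebra, and set $M = N \rtimes \Lambda$. Then for every nonzero projection $p \in M$ and every homomorphism $\pi : \Gamma \to \mathscr U(pMp)$, we have $\pi(\Gamma)'' \prec_M N$.

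In particular, every homomorphism $\Gamma \to \mathscr U(\rM_k(\C) \otimes \rL(\Lambda))$ generates an atomic von Neumann algebra.
\end{letterthm}

One higher rank factor is enough to rule out embeddings.

\begin{letterthm}\label{thm-embed}
Assume that some simple factor of $G$ has real rank at least $2$, and let $\Lambda \in \sS$.
\begin{itemize}
\item[$(\rm i)$] If $(N, \tau)$ is amenable, then $\rL(\Gamma)$ embeds into no corner of a tracial crossed product $N \rtimes \Lambda$.
\item[$(\rm ii)$] The groups $\Gamma$ and $\Lambda$ are not von Neumann equivalent in the sense of \cite{IPR24}.
\end{itemize}
\end{letterthm}

For instance, $\rL(\SL_3(\Z))$ embeds neither into $\rL(\Out(\F_n))$ nor into $\rL(\Mod(\Sigma_g))$, for any $n$ and $g$. For $\Lambda$ hyperbolic and $N = \C$, item $(\rm i)$ follows from weak amenability \cite{Ha16, Oz08}. For $\Out(\F_n)$, property (T) gives no obstruction, since the target has it for $n \geq 6$ \cite{KKN21}. Isomorphisms of mapping class group factors were recently classified by Chifan--Flood--Suzuki \cite{CFS26}. To our knowledge, Theorems \ref{thm-main} and \ref{thm-embed} are new for both families, already for $N = \C$.

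We take the geometric input, and the induction on $\Lambda$, from \cite{GHL22}. The ergodic theoretic part of that paper forms products of equivariant measures on a boundary and takes barycenters of triples. Here the measures are operator valued and do not commute, so such products are not available. Instead, we induce to $G$, as in \cite{BH21}, and we push an orbit map of $\Lambda$ to infinity along a {\em singular} direction of $G$. This produces an equivariant ucp map defined on a compact $\Lambda$-space. Its values are fixed by a unipotent subgroup, and on the boundary part they are fixed by a copy of $\SL_2(\Z)$ as well. In contrast with \cite{Ho24}, we do not need this map to be multiplicative. We dilate it and play amenability of the boundary action against relative property (T). This use of a centralizer together with an amenable action at infinity goes back to Ozawa \cite{Oz04}; see also \cite{BC15}.

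For linear targets, \cite{Ma91} and \cite{OAI26} suggest that every embedding should come from virtual homomorphisms and finite dimensional unitary representations. This is false. For a matrix $\gamma$, write $|\gamma| = \max_{i,j} |\gamma_{ij}|$.

\begin{letterthm}\label{thm-linear}
Let $\Gamma$ be any infinite subgroup of $\SL_n(\Z)$ and set $\Lambda = \SL_{2n+1}(\Z)$. There exists a trace preserving embedding $\pi : \rL(\Gamma) \to \rL(\Lambda)$ such that
$$|\tau(\pi(u_\gamma) u_\lambda^*)| \leq |\gamma|^{-1} \quad \text{for all } \gamma \in \Gamma, \ \lambda \in \Lambda.$$
Consequently, if $\Gamma_0 < \Gamma$ is infinite, if $\delta : \Gamma_0 \to \Lambda$ and $\rho : \Gamma_0 \to \mathscr U(k)$ are homomorphisms and if $X \in \rM_{1,k}(\C) \otimes \rL(\Lambda)$ satisfies $\pi(u_\gamma) X = X (\rho(\gamma) \otimes u_{\delta(\gamma)})$ for all $\gamma \in \Gamma_0$, then $X = 0$.
\end{letterthm}

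The construction is elementary. It uses the cocycle of $\SL_n(\Z) \curvearrowright \T^n$ with values in $\Z^n \rtimes \SL_n(\Z)$ that appears in \cite{PV11}, and the obstruction is the height of \cite{IPV13}.

We do not settle the linear case. In particular, we do not know whether the existence of an embedding $\rL(\Gamma) \to \rL(\Lambda)$, for higher rank lattices $\Gamma$ and $\Lambda$, forces $\Gamma$ to embed virtually into $\Lambda$. Our results also leave out irreducible lattices in products of rank one groups.

\section{Proofs of the main results}

We use a one-sided version of the von Neumann couplings of \cite{IPR24}. The fundamental domain is replaced by a positive element, so that the notion passes to invariant corners.

\begin{defn*}
Let $H$ be a locally compact second countable group and $\Lambda$ a countable group. An {\em $(H, \Lambda)$-system} is a nonzero von Neumann algebra $\sM$ with a faithful normal semifinite trace $\Tr$ and commuting continuous trace preserving actions $\sigma : H \curvearrowright \sM$ and $\alpha : \Lambda \curvearrowright \sM$, for which there is $a \in \sM_+$ such that
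$$\sum_{\lambda \in \Lambda} \alpha_\lambda(a) = 1 \quad \text{and} \quad \Tr(a) < \infty.$$
We call $a$ a {\em fundamental element} and we write $a_\lambda = \alpha_\lambda(a)$. The system is {\em bounded} if $\sM^H$ contains a nonzero projection of finite trace.
\end{defn*}

From now on, $S$ denotes $\SL_3(\R)$ or $\Sp_4(\R)$. In these two cases respectively, we set
$$g = \operatorname{diag}(2, 2, \tfrac14), \quad L = \left\{ \begin{pmatrix} h & 0 \\ 0 & 1 \end{pmatrix} \right\}, \quad U = \left\{ \begin{pmatrix} 1_2 & v \\ 0 & 1 \end{pmatrix} \right\},$$
$$g = \operatorname{diag}(2, 2, \tfrac12, \tfrac12), \quad L = \left\{ \begin{pmatrix} h & 0 \\ 0 & {}^th^{-1} \end{pmatrix} \right\}, \quad U = \left\{ \begin{pmatrix} 1_2 & w \\ 0 & 1_2 \end{pmatrix} \right\},$$
where $h \in \SL_2(\Z)$, $v \in \Z^2$ and $w \in \rM_2(\Z)$ is symmetric. We use the following facts.
\begin{itemize}
\item $L$ commutes with $g$, and $g^{-n} u g^n \to e$ for every $u \in U$.
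\item The pair $(LU, U)$ has relative property (T) \cite{Bu91}.
\item In a continuous unitary representation of a connected simple Lie group with finite center, a vector fixed by an unbounded subgroup is fixed by the whole group (Moore's theorem, see \cite[Chapter 2]{Zi84}).
\end{itemize}
Denote by $\sC$ the class of countable groups $\Lambda$ such that every $(S, \Lambda)$-system is bounded, for both choices of $S$. Our goal is to show that $\sS \subset \sC$.

\begin{lem}\label{lem-trace}
Let $\sM$ be an $(H, \Lambda)$-system and $\Lambda_0 < \Lambda$ a subgroup. Then
$$\Tr_{\Lambda_0}(x) = \sum_{t\Lambda_0 \in \Lambda/\Lambda_0} \Tr(a \, \alpha_t(x)), \quad x \in \sM^{\Lambda_0}_+,$$
defines a faithful normal semifinite trace on $\sM^{\Lambda_0}$, which is invariant under $H$ and under the normalizer of $\Lambda_0$. If $p \in \sM^{H \times \Lambda_0}$ is a nonzero projection with $\Tr_{\Lambda_0}(p) < \infty$, then $p \sM p$ is an $(H, \Lambda_0)$-system.
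\end{lem}

\begin{proof}
Let $T$ be a set of representatives of $\Lambda/\Lambda_0$ and set $b = \sum_{t \in T} a_{t^{-1}}$. Then $\sum_{\lambda \in \Lambda_0} \alpha_\lambda(b) = 1$ and $\Tr_{\Lambda_0}(x) = \Tr(b^{1/2} x b^{1/2})$. This weight is normal. It is faithful because the $\Lambda_0$-translates of $b$ sum to $1$. Let $b' \in \sM_+$ be any element whose $\Lambda_0$-translates sum to $1$. For $y \in \sM^{\Lambda_0}$, we have
$$\|y b^{1/2}\|_2^2 = \sum_{\lambda \in \Lambda_0} \|\alpha_\lambda(b')^{1/2} y b^{1/2}\|_2^2 = \sum_{\lambda \in \Lambda_0} \|b'^{1/2} y \, \alpha_{\lambda^{-1}}(b)^{1/2}\|_2^2 = \|y^* b'^{1/2}\|_2^2.$$
So $\Tr_{\Lambda_0}$ is a trace and it can be computed with $b'$ in place of $b$. This gives the invariance. The elements $\sum_{\lambda \in \Lambda_0} a_{\lambda t^{-1}} \in \sM^{\Lambda_0}$, for $t \in T$, sum to $1$ and each has trace $\Tr(a)$ for $\Tr_{\Lambda_0}$. This gives semifiniteness. Finally, $pbp$ is a fundamental element for $\Lambda_0 \curvearrowright p \sM p$.
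\end{proof}

\begin{lem}\label{lem-permanence}
The class $\sC$ contains the finite groups and is stable under subgroups, extensions and finite index overgroups.
\end{lem}

\begin{proof}
If $\Lambda$ is finite, then $\Tr(1) < \infty$ in every system. If $\Lambda_0 < \Lambda$ has finite index, then every $(S, \Lambda)$-system is an $(S, \Lambda_0)$-system by Lemma \ref{lem-trace}.

Let $\Lambda_0 \lhd \Lambda$ with $\Lambda_0, \Lambda/\Lambda_0 \in \sC$, and let $\sM$ be an $(S, \Lambda)$-system. Then $(\sM^{\Lambda_0}, \Tr_{\Lambda_0})$ is an $(S, \Lambda/\Lambda_0)$-system with fundamental element $\sum_{\lambda \in \Lambda_0} a_\lambda$. Since it is bounded, there is a projection $p$ as in Lemma \ref{lem-trace}. The $(S, \Lambda_0)$-system $p \sM p$ is bounded, and hence so is $\sM$.

Let $\Lambda_0 < \Lambda \in \sC$ and let $\sM$ be an $(S, \Lambda_0)$-system. Consider the algebra of bounded maps $F : \Lambda \to \sM$ such that $F(\lambda s) = \alpha_s^{-1}(F(\lambda))$ for $s \in \Lambda_0$, with trace $\sum_{\Lambda/\Lambda_0} \Tr(F(\lambda))$. The group $\Lambda$ acts by left translation and $S$ acts pointwise. The map supported on $\Lambda_0$ with $F(e) = a$ is a fundamental element. So there is a nonzero $S$-invariant projection of finite trace, and any of its nonzero values shows that $\sM$ is bounded.
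\end{proof}

Let $\sM$ be an $(S, \Lambda)$-system and $Y$ a standard Borel $\Lambda$-space. An {\em equivariant measure} on $Y$ is an ultraweakly countably additive map $\Phi$ from the Borel subsets of $Y$ to $\sM_+$ such that $\Phi(Y) = 1$ and $\Phi(\lambda B) = \alpha_\lambda(\Phi(B))$. We also write $\Phi(f) = \int f \, {\rm d}\Phi$. When $\Lambda$ acts by homeomorphisms on a compact metrizable space $Y$, equivariant measures correspond to $\Lambda$-equivariant ucp maps $\rC(Y) \to \sM$. We say that $\Phi$ is {\em fixed} by a subgroup of $S$ if all its values are.

The next two lemmas give two ways of deducing boundedness from an equivariant measure.

\begin{lem}\label{lem-countable}
Let $\sM$ be an $(S, \Lambda)$-system and $\Phi$ an equivariant measure on $Y$ that is fixed by $U$. Let $Y_0 \subset Y$ be an invariant Borel subset with $\Phi(Y_0) \neq 0$. Assume that there is an equivariant Borel map $\kappa$ from $Y_0$ to a countable $\Lambda$-set all of whose stabilizers lie in $\sC$. Then $\sM$ is bounded.
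\end{lem}

\begin{proof}
Choose a point $d$ such that $x = \Phi(\kappa^{-1}(d)) \neq 0$, and let $\Lambda_0$ be its stabilizer. Then $x \in \sM^{\Lambda_0}$ and $\sum_{t \in \Lambda/\Lambda_0} \alpha_t(x) \leq 1$, so $\Tr_{\Lambda_0}(x) \leq \Tr(a)$. Thus $x$ is a $U$-invariant vector of $\rL^2(\sM^{\Lambda_0}, \Tr_{\Lambda_0})$. By Moore's theorem, it is $S$-invariant. For small $\varepsilon > 0$, Lemma \ref{lem-trace} applies to $p = \mathbf 1_{[\varepsilon, 1]}(x)$. Since $\Lambda_0 \in \sC$, the system $p \sM p$ is bounded.
\end{proof}

A Borel action $\Lambda \curvearrowright \Delta$ is {\em universally amenable} if for every quasi-invariant $\nu \in \Prob(\Delta)$ there are Borel maps $m_k : \Delta \to \Prob(\Lambda)$ such that, for every $s \in \Lambda$,
\begin{equation}\label{eq-amenable}
\|m_k(x) - s \cdot m_k(s^{-1} x)\|_1 \to 0 \quad \text{in } \nu\text{-measure}.
\end{equation}
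Equivalently, each action $\Lambda \curvearrowright (\Delta, \nu)$ is amenable in Zimmer's sense \cite{AR00}.

\begin{lem}\label{lem-amenable}
Let $\sM$ be an $(S, \Lambda)$-system. If some universally amenable $\Lambda$-space $\Delta$ carries an equivariant measure $\Psi$ that is fixed by $LU$, then $\sM$ is bounded.
\end{lem}

\begin{proof}
Composing $\Psi$ with a faithful normal state gives a quasi-invariant measure $\nu \in \Prob(\Delta)$ with the same null sets as $\Psi$. We regard $\Psi$ as a normal ucp map $\rL^\infty(\Delta, \nu) \to \sM$.

{\em Dilation.} Set $\mathscr H = \rL^2(\sM, \Tr)$. Let $\mathscr K$ be the Hilbert space obtained from $\rL^\infty(\Delta, \nu) \odot \mathscr H$ and the form
$$\langle f \otimes \xi, f' \otimes \xi' \rangle = \langle \Psi(\overline{f'} f) \xi, \xi' \rangle.$$
Multiplication on the first leg gives a normal representation $E$ of $\rL^\infty(\Delta, \nu)$. The second leg makes $\mathscr K$ a normal right $\sM$-module. The group $\Lambda$ acts unitarily on $\mathscr K$ through both legs. Since $\Psi$ is fixed by $LU$, this group acts unitarily through the second leg, and it commutes with $E$ and with $\Lambda$. The isometry $V : \mathscr H \to \mathscr K : \xi \mapsto 1 \otimes \xi$ is right $\sM$-linear and $(LU \times \Lambda)$-equivariant.

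Let $\sN$ be the commutant of the right $\sM$-action on $\mathscr K$. It contains the range of $E$, and $V^* \sN V = \sM$. It has a unique faithful normal semifinite trace $\widetilde{\Tr}$ such that $\widetilde{\Tr}(RR^*) = \Tr(R^*R)$ for all bounded right $\sM$-linear maps $R : \mathscr H \to \mathscr K$. The groups $LU$ and $\Lambda$ act on $\sN$ by conjugation, and by uniqueness they preserve $\widetilde{\Tr}$. We still denote these actions by $\sigma$ and $\alpha$.

{\em Averaging.} Take $m_k$ as in \eqref{eq-amenable} and set $h_{k, \lambda}(x) = m_k(x)(\lambda)^{1/2}$. Define ucp maps
$$\Theta_k : \sN \to \sM : T \mapsto \sum_{\lambda \in \Lambda} V^* E(h_{k, \lambda}) \, \alpha_\lambda(T) \, E(h_{k, \lambda}) V.$$
They are $LU$-equivariant. For $s \in \Lambda$, the element $\alpha_s(\Theta_k(T))$ is given by the same formula, with $m_k(x)$ replaced by $s \cdot m_k(s^{-1} x)$. Let $\xi \in \mathscr H$ be a unit vector and set $\nu_\xi = \langle \Psi(\, \cdot \,) \xi, \xi \rangle \ll \nu$. Using $|t^{1/2} - t'^{1/2}|^2 \leq |t - t'|$, we obtain
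$$|\langle (\alpha_s(\Theta_k(T)) - \Theta_k(T)) \xi, \xi \rangle|^2 \leq 4 \|T\|^2 \int_\Delta \|m_k(x) - s \cdot m_k(s^{-1} x)\|_1 \, {\rm d}\nu_\xi(x),$$
and the right hand side tends to $0$. Hence any pointwise ultraweak cluster point of $(\Theta_k)$ is an $LU$-equivariant ucp map $\Theta : \sN \to \sM^\Lambda$. By Lemma \ref{lem-trace}, the trace $\Tr_\Lambda$ on $\sM^\Lambda$ is finite and $S$-invariant. Therefore $\Tr(a)^{-1} \Tr_\Lambda \circ \, \Theta$ is an $LU$-invariant state on $\sN$.

{\em Rigidity.} By Day's convexity argument and the Powers--St\o rmer inequality, the representation of $LU$ on $\rL^2(\sN, \widetilde{\Tr})$ has almost invariant unit vectors. Relative property (T) yields a nonzero $U$-invariant vector, and thus a nonzero $U$-invariant projection $q \in \sN$ of finite trace. The subspaces $E(f) V \mathscr H$ span a dense subspace of $\mathscr K$, so $R = q E(f) V \neq 0$ for some $f$. Then $R^*R \in \sM_+$ is nonzero and $U$-invariant, and
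$$\Tr(R^*R) = \widetilde{\Tr}(RR^*) \leq \|f\|_\infty^2 \, \widetilde{\Tr}(q) < \infty.$$
By Moore's theorem, $R^*R$ is $S$-invariant. A spectral projection of $R^*R$ shows that $\sM$ is bounded.
\end{proof}

We can now prove our criterion. Its hypotheses are modeled on the geometric rigidity of \cite{GHL22}, with condition $(\rm ii)$ in place of a barycenter map.

\begin{thm}\label{thm-criterion}
Let $\Lambda$ act by homeomorphisms on a compact metrizable space $K$. Let $o \in K$, let $K_\infty \subset K$ be an invariant Borel subset and let $\theta : K_\infty \to \Delta$ be an equivariant Borel map to a standard Borel $\Lambda$-space. Assume the following.
\begin{itemize}
\item[$(\rm i)$] There is an equivariant Borel map from $K \setminus K_\infty$ to a countable $\Lambda$-set all of whose stabilizers lie in $\sC$.
\item[$(\rm ii)$] If $s, \lambda_n \in \Lambda$ satisfy $\lambda_n o \to x \in K_\infty$ and $\lambda_n s o \to y \in K_\infty$, then $\theta(x) = \theta(y)$.
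\item[$(\rm iii)$] The action $\Lambda \curvearrowright \Delta$ is universally amenable.
\end{itemize}
Then $\Lambda \in \sC$.
\end{thm}

\begin{proof}
Let $\sM$ be an $(S, \Lambda)$-system with fundamental element $a$. Define the $\Lambda$-equivariant ucp map
$$D_a : \rC(K) \to \sM : f \mapsto \sum_{\lambda \in \Lambda} f(\lambda o) \, a_\lambda.$$
For $h \in S$, the element $\sigma_h(a)$ is again fundamental and $\sigma_h \circ D_a = D_{\sigma_h(a)}$. All limits in $n$ below are taken along a fixed nonprincipal ultrafilter. The pointwise ultraweak limit $\Phi = \lim_n \sigma_{g^n} \circ D_a$ is an equivariant measure on $K$.

We test $\Phi$ against the normal states $\omega$ for which there is $C > 0$ such that
\begin{equation}\label{eq-state}
\sum_{\lambda \in \Lambda} \omega(\alpha_\lambda(x)) \leq C \Tr(x) \quad \text{for all } x \in \sM_+.
\end{equation}
These states separate the points of $\sM$. Indeed, for $F \subset \Lambda$ finite and $y \in \sM_+$, set $a_F = \sum_{\lambda \in F} a_\lambda$.Since $a_F y a_F \leq \|y\| a_F$, the functional $\Tr(a_F y a_F \, \cdot \,)$ satisfies \eqref{eq-state} with $C = \|y\| \, |F|$. If all these functionals vanish at $T$, then $a_F T a_F = 0$ for all $F$, and so $T = 0$. Fix such a state $\omega$. The states $\omega_n = \omega \circ \sigma_{g^n}$ satisfy \eqref{eq-state} with the same constant $C$.

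{\em Step 1: $\Phi$ is fixed by $U$.} Let $u \in U$ and set $u_n = g^{-n} u g^n$. For $f \in \rC(K)$, we have
\begin{align*}
|\omega(\sigma_u(\Phi(f)) - \Phi(f))| &= \lim_n |\omega_n(D_{\sigma_{u_n}(a)}(f) - D_a(f))| \\
&\leq C \|f\|_\infty \lim_n \|\sigma_{u_n}(a) - a\|_1 = 0.
\end{align*}

If $\Phi(K \setminus K_\infty) \neq 0$, then $\sM$ is bounded by $(\rm i)$ and Lemma \ref{lem-countable}. So we may assume that $\Phi(K_\infty) = 1$. Then $\Psi = \theta_* \Phi$ is an equivariant measure on $\Delta$ that is fixed by $U$.

{\em Step 2: $\Psi$ is fixed by $L$.} Let $h \in L$ and set $a' = \sigma_h(a)$. Since $h$ commutes with $g$, we have $\sigma_h \circ \Phi = \lim_n \sigma_{g^n} \circ D_{a'}$. Set $\nu = \omega \circ \Phi$ and $\nu' = \omega \circ \sigma_h \circ \Phi$. Both probability measures are concentrated on $K_\infty$, and we have to show that $\theta_* \nu = \theta_* \nu'$.

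As $0 \leq a, a' \leq 1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq-CS}
|\omega_n(a_\lambda a'_{\lambda s})| \leq \omega_n(a_\lambda)^{1/2} \, \omega_n(a'_{\lambda s})^{1/2} \quad \text{for all } \lambda, s \in \Lambda.
\end{equation}
So for each $s \in \Lambda$ we can define a complex measure $\eta_s$ on $K \times K$ by
$$\eta_s(\varphi) = \lim_n \sum_{\lambda \in \Lambda} \varphi(\lambda o, \lambda s o) \, \omega_n(a_\lambda a'_{\lambda s}), \quad \varphi \in \rC(K \times K).$$
It is supported on the closure of $\Lambda \cdot (o, so)$. By \eqref{eq-CS}, we have $|\eta_s|(f \otimes f') \leq \nu(f^2)^{1/2} \nu'(f'^2)^{1/2}$ for all continuous $f, f' \geq 0$, and hence for all bounded Borel $f, f' \geq 0$. Thus $\eta_s$ is concentrated on $K_\infty \times K_\infty$. By $(\rm ii)$, we have $\theta(x) = \theta(y)$ for $|\eta_s|$-almost every $(x, y)$. The two marginals $\eta_s^1$ and $\eta_s^2$ of $\eta_s$ therefore satisfy
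\begin{equation}\label{eq-marginals}
\theta_* \eta_s^1 = \theta_* \eta_s^2.
\end{equation}

For $F \subset \Lambda$ finite, set $r = 1 - \sum_{s \in F} a'_s$ and $r' = 1 - \sum_{s \in F} a_{s^{-1}}$. For $f \in \rC(K)$, we have
\begin{align*}
\omega_n(D_a(f)) &= \sum_{s \in F} \sum_{\lambda \in \Lambda} f(\lambda o) \, \omega_n(a_\lambda a'_{\lambda s}) + \sum_{\lambda \in \Lambda} f(\lambda o) \, \omega_n(\alpha_\lambda(a r)), \\
\omega_n(D_{a'}(f)) &= \sum_{s \in F} \sum_{\lambda \in \Lambda} f(\lambda s o) \, \omega_n(a_\lambda a'_{\lambda s}) + \sum_{\lambda \in \Lambda} f(\lambda o) \, \omega_n(\alpha_\lambda(r' a')).
\end{align*}
The remainders are controlled uniformly in $n$. Indeed, by Cauchy--Schwarz and \eqref{eq-state},
$$\sum_{\lambda} |\omega_n(\alpha_\lambda(a r))| \leq \Big( \sum_\lambda \omega_n(a_\lambda) \Big)^{1/2} \Big( \sum_\lambda \omega_n(\alpha_\lambda(r a r)) \Big)^{1/2} \leq C^{1/2} \|r a^{1/2}\|_2,$$
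and likewise for $r' a'$. In total variation norm, we obtain
$$\Big\| \nu - \nu' - \sum_{s \in F} (\eta_s^1 - \eta_s^2) \Big\| \leq C^{1/2} \big( \|r a^{1/2}\|_2 + \|r' a'^{1/2}\|_2 \big).$$
By \eqref{eq-marginals}, the right hand side also bounds $\|\theta_* \nu - \theta_* \nu'\|$. As $F$ increases to $\Lambda$, the contractions $r$ and $r'$ tend to $0$ strongly. Hence $\theta_* \nu = \theta_* \nu'$.

We have shown that $\Psi$ is fixed by $LU$. By $(\rm iii)$ and Lemma \ref{lem-amenable}, the system $\sM$ is bounded.
\end{proof}

Suppose that $\Delta$ is the Gromov boundary of a hyperbolic graph $Z$ on which $\Lambda$ acts, and let $z \in Z$. Since $\lambda_n z$ and $\lambda_n s z$ stay at bounded distance, condition $(\rm ii)$ follows from the implication
\begin{equation}\label{eq-convergence}
\lambda_n o \to x \in K_\infty \quad \Longrightarrow \quad \lambda_n z \to \theta(x) \text{ in } Z \cup \partial Z.
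\end{equation}

\begin{thm}\label{thm-class}
We have $\sS \subset \sC$.
\end{thm}

\begin{proof}
By Lemma \ref{lem-permanence}, which we use freely, it is enough to treat the groups listed in the definition of $\sS$.

{\em Amenable and hyperbolic groups.} If $\Lambda$ is amenable, apply Theorem \ref{thm-criterion} with $K = K_\infty = \Delta$ a point. If $\Lambda$ is infinite hyperbolic, take $K = \Lambda \cup \partial \Lambda$, $o = e$ and $K_\infty = \Delta = \partial \Lambda$. Condition $(\rm iii)$ is Adams' theorem \cite{Ad94}.

{\em Mapping class groups.} Let $\Sigma$ be a surface of genus $j$ with $m$ punctures. We argue by induction on the complexity $3j - 3 + m$. If it is at most $1$, then $\Mod(\Sigma)$ is finite or virtually free. Otherwise, let $K$ be Thurston's compactification of the Teichm\"uller space, $o$ a point of the Teichm\"uller space and $Z$ the curve graph. Let $K_\infty$ be the set of projective measured foliations having positive intersection number with every essential simple closed curve. Klarreich \cite{Kl99} constructed an equivariant continuous map $\theta : K_\infty \to \partial Z$ satisfying \eqref{eq-convergence}, and Kida \cite{Ki08} proved that the action on $\partial Z$ is universally amenable.

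To each point of $K \setminus K_\infty$ we attach a nonempty finite set of curves, in an equivariant Borel way. For a hyperbolic metric, we take its shortest curves. For a foliation, we consider the curves having zero intersection number with it, and we keep those that are disjoint from all the others. The stabilizer of such a finite set virtually fixes a curve. The stabilizer of a curve is virtually an extension, with cyclic kernel, of a subgroup of a product of mapping class groups of smaller complexity. Thus $(\rm i)$ holds by induction, and $\Mod(\Sigma) \in \sC$.

{\em Free products.} Let $A = A_1 \ast \cdots \ast A_k \ast \F_r$ be a torsion-free hyperbolic group, with each $A_i$ nontrivial, and set $\sF = \{[A_1], \dots, [A_k]\}$. Free factors of $A$ are again torsion-free hyperbolic. Denote by $\Out(A, \sF^{(\rm t)})$ the group of classes of automorphisms whose restriction to each $A_i$ is the conjugation by some element of $A$. We show that $\Lambda = \Out(A, \sF^{(\rm t)})$ lies in $\sC$, by induction on $c = k + 2r$.

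If $k + r \leq 1$, then $\Lambda$ is finite. If $(k, r) = (2, 0)$, then $\Lambda \cong A_1/\mathscr Z(A_1) \times A_2/\mathscr Z(A_2)$. If $(k, r) = (1, 1)$, then $\Lambda$ is virtually $(A_1 \times A_1)/\mathscr Z(A_1)$ (see \cite{Le05}). The center $\mathscr Z(A_i)$ is trivial unless $A_i \cong \Z$, so all these groups lie in $\sC$.

In the other cases, let $K$ be the projectivized closure of the outer space of $(A, \sF)$, which is compact metrizable \cite{Hor17}. Let $o$ be a point of outer space, $K_\infty$ the Borel set of arational trees and $Z$ the relative free factor graph. We use the following results, which also form the geometric input of \cite{GHL22}.
\begin{itemize}
\item The graph $Z$ is hyperbolic, and there is an equivariant continuous map $\theta : K_\infty \to \partial Z$ satisfying \eqref{eq-convergence} \cite{BR15, GH22}.
\item The action $\Lambda \curvearrowright \partial Z$ is universally amenable \cite{BGH22, GHL22}.
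\item There is an equivariant Borel map from $K \setminus K_\infty$ to the set of nonempty finite sets of conjugacy classes of proper nonperipheral free factors of $(A, \sF)$ \cite{Re12, Hor14, GHL22}.
\end{itemize}
By Theorem \ref{thm-criterion}, it remains to check that the stabilizer $\Lambda_B$ of the class of such a free factor $B$ lies in $\sC$. The factor $B$ inherits a decomposition $(B, \sF_B)$ of complexity $c_B$, with $2 \leq c_B < c$. Restriction gives a homomorphism $\Lambda_B \to \Out(B, \sF_B^{(\rm t)})$. Its kernel is contained in $\Out(A, \sF'^{(\rm t)})$, where $\sF'$ consists of $[B]$ and of the classes $[A_i]$ that are not conjugate into $B$. The complexity of $(A, \sF')$ is $c + 1 - c_B < c$. By induction, $\Lambda_B \in \sC$. The case $k = 0$ gives $\Out(\F_r) \in \sC$.

{\em The groups $\Out(A)$.} Take a Grushko decomposition of $A$, so that each $A_i$ is one-ended. A finite index subgroup of $\Out(A)$ maps to $\prod_i \Out(A_i)$ with kernel $\Out(A, \sF^{(\rm t)})$. By \cite{Le05}, each $\Out(A_i)$ is virtually an extension, with abelian kernel, of a finite product of mapping class groups of hyperbolic surfaces. For a nonorientable surface, the mapping class group embeds into that of the orientation cover. Hence $\Out(A) \in \sC$.
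\end{proof}

We record three standard constructions before proving the main results.

First, a $(\Gamma, \Lambda)$-system $\sM_0$ induces a $(G, \Lambda)$-system
$$\sM = \{F \in \rL^\infty(G, \sM_0) \mid F(h\gamma) = \sigma_\gamma^{-1}(F(h)) \text{ for all } \gamma \in \Gamma\},$$
with trace $\int_{G/\Gamma} \Tr(F(h)) \, {\rm d}h$. Here $G$ acts by left translation and $\Lambda$ acts pointwise. The map that equals $a$ on a Borel fundamental domain of $\Gamma$ is a fundamental element. We have $\sM^G = \sM_0^\Gamma$, and the representation $\rL^2(\sM)$ of $G$ is induced from the representation $\rL^2(\sM_0)$ of $\Gamma$.

Second, let $M = N \rtimes \Lambda$ and let $\pi : \Gamma \to \mathscr U(pMp)$ be a homomorphism. The corner $p \langle M, e_N \rangle p$ of the basic construction, with its canonical trace, is a $(\Gamma, \Lambda)$-system for
\begin{equation}\label{eq-basic}
\sigma_\gamma = \operatorname{Ad}(\pi(\gamma)), \quad \alpha_\lambda = \operatorname{Ad}(J u_\lambda J), \quad a = p e_N p.
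\end{equation}
Indeed, $J u_\lambda J$ commutes with $M$ and conjugates $e_N$ to $u_\lambda^* e_N u_\lambda$, and these projections sum to $1$.

Third, let $G_1$ be a simple factor of $G$ of real rank at least $2$. For one of the two choices of $S$, there is a continuous homomorphism $S \to G_1$ with finite kernel and closed image \cite[Proposition I.1.6.2]{Ma91}. By Theorem \ref{thm-class} and Moore's theorem,
\begin{equation}\label{eq-bounded}
\text{every } (G_1, \Lambda)\text{-system with } \Lambda \in \sS \text{ is bounded}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Write $G = G_1 \times \cdots \times G_d$ as the product of its simple factors, and let $\sM$ be the $(G, \Lambda)$-system induced from \eqref{eq-basic}. Let $z$ be the supremum of the finite trace projections of $\sM^{G_1}$. It is $(G \times \Lambda)$-invariant. If $z \neq 1$, then $(1 - z) \sM (1 - z)$ is a $(G_1, \Lambda)$-system that is not bounded, contradicting \eqref{eq-bounded}. So $\Tr$ is semifinite on $\sM^{G_1}$. The trace preserving conditional expectation onto $\sM^{G_1}$ is $\Lambda$-equivariant, so it maps a fundamental element to a fundamental element. Thus $\sM^{G_1}$ is a $(G_2 \times \cdots \times G_d, \Lambda)$-system. Repeating the argument, we find a nonzero projection of finite trace in
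$$\sM^G = \pi(\Gamma)' \cap p \langle M, e_N \rangle p.$$
By \cite[Theorem 2.1]{Po06}, this means that $\pi(\Gamma)'' \prec_M N$.

For the last assertion, take $N = \rM_k(\C)$ with the trivial action. A diffuse algebra does not intertwine into $\rM_k(\C)$. Applying the above to $\gamma \mapsto \pi(\gamma) q$, for each nonzero central projection $q \in \pi(\Gamma)''$, we see that $\pi(\Gamma)''$ has no diffuse direct summand.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-embed}]
Let $G_1$ be a simple factor of real rank at least $2$. We claim that for no $(\Gamma, \Lambda)$-system $\sM_0$ is the representation of $\Gamma$ on $\rL^2(\sM_0)$ tempered, that is, weakly contained in the regular representation. Indeed, temperedness passes to the induced representation $\rL^2(\sM)$, and then to its restriction to $G_1$. By \eqref{eq-bounded}, this restriction has a nonzero invariant vector, whereas $G_1$ is not amenable.

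$(\rm i)$ Suppose that $\pi : \rL(\Gamma) \to pMp$ is a unital normal embedding, where $M = N \rtimes \Lambda$. As $N$ is amenable, the $M$-$M$-bimodule $\rL^2(\langle M, e_N \rangle) = \rL^2(M) \otimes_N \rL^2(M)$ is weakly contained in $\rL^2(M) \otimes \rL^2(M)$. The representation of $\Gamma$ on $p\rL^2(M)$ is contained in a multiple of the regular one. So the system \eqref{eq-basic} contradicts the claim.

$(\rm ii)$ A von Neumann coupling of $\Gamma$ and $\Lambda$ is a semifinite von Neumann algebra with commuting trace preserving actions, each having a fundamental element that is a projection. The translates of these two projections generate a $(\Gamma, \Lambda)$-system $\sM_0$. If $q$ is the projection associated with $\Gamma$, then $\rL^2(\sM_0) = \bigoplus_\gamma \sigma_\gamma(q \rL^2(\sM_0))$ is a multiple of the regular representation. This again contradicts the claim.
\end{proof}

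\begin{proof}[Proof of Theorem \ref{thm-linear}]
Write $\T^n = \R^n/\Z^n$ and let $\Gamma$ act on $Y = \T^n \times \T^n$ by $\gamma(x, y) = (\gamma x, {}^t\gamma^{-1} y)$. By Fourier transform,
$$\rL^\infty(Y) \rtimes \Gamma = \rL(\Z^{2n} \rtimes \Gamma) \subset \rL(\SL_{2n+1}(\Z)).$$
For $x \in \T^n$, denote by $\tilde x$ its lift to $[0, 1)^n$, and set $b(\gamma, x) = \gamma \tilde x - \widetilde{\gamma x} \in \Z^n$. Then $b(\gamma\gamma', x) = b(\gamma, \gamma' x) + \gamma \, b(\gamma', x)$. It follows that the functions
$$c_\gamma(x, y) = \exp\big( 2 \pi {\rm i} \, \langle \gamma^{-1} b(\gamma, x), y \rangle \big)$$
satisfy $c_{\gamma\gamma'} = (c_\gamma \circ \gamma') \, c_{\gamma'}$. So $\gamma \mapsto u_\gamma c_\gamma$ is a homomorphism, and $\tau(u_\gamma c_\gamma) = 0$ for $\gamma \neq e$. It extends to a trace preserving embedding $\pi$ of $\rL(\Gamma)$.

The nonzero Fourier coefficients of $\pi(u_\gamma)$ are those of the function $c_\gamma$. Integrating first in $y$, we see that the coefficient of $c_\gamma$ at $(m, m') \in \Z^n \times \Z^n$ is bounded in modulus by the Lebesgue measure of
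$$\{\tilde x \in [0, 1)^n \mid \gamma \tilde x \in \gamma m' + [0, 1)^n\}.$$
Choose $i, j$ with $|\gamma_{ij}| = |\gamma|$. Once the other coordinates are fixed, $\tilde x_j$ is confined to an interval of length $|\gamma|^{-1}$. This proves the inequality.

For $v \in \rL(\Lambda)$, set $h(v) = \max_\lambda |\tau(v u_\lambda^*)|$. We have $h(v \pi(u_\gamma) w) \to 0$ as $\gamma \to \infty$, for all $v, w \in \C[\Lambda]$. Since $h \leq \| \cdot \|_2$, the same holds for all $v, w \in \rL(\Lambda)$. Now let $X$ be as in the statement. For $\gamma \in \Gamma_0$, we have
$$(\id \otimes \tau)\big( X^* \pi(u_\gamma) X (1 \otimes u_{\delta(\gamma)}^*) \big) = (\id \otimes \tau)(X^*X) \, \rho(\gamma).$$
The left hand side tends to $0$ as $\gamma \to \infty$ in $\Gamma_0$, and the right hand side has constant norm. Hence $X = 0$.
\end{proof}

\end{document}
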